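\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\proofpart}[1]{\medskip\noindent\underline{\it #1}\medskip}
\title[Dimension and geometry of H\'enon attractors]
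{On the dimension and the exceptional pieces of period doubling attractors for H\'enon-like maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The period doubling Cantor attractor of a strongly dissipative H\'enon-like map is not smoothly conjugate to the Feigenbaum attractor and typically has unbounded geometry. M.~Lyubich and M.~Martens have proved that one-dimensional geometry nevertheless survives almost everywhere.

We show that the attractor is always Ahlfors regular, with the dimension $0.538\ldots$ of the Feigenbaum attractor. This answers a question of A.~Avila. We also find the law obeyed by the pieces where universality fails: among the $2^n$ pieces of level $n$, their number is a universal multiple of $n/|\log b|$, up to $O(\log n)$, where $b$ is the average Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

A unimodal map at the end of a period doubling cascade has an attracting Cantor set. Feigenbaum~\cite{Fe} and Coullet and Tresser~\cite{CT} observed that the small scale geometry of this set is the same for all such maps with a quadratic critical point, and traced this to a fixed point of renormalization. Their picture has since been proved, see~\cite{La,Su}. All these attractors are smoothly conjugate to the attractor $\CC_*$ of the fixed point. In particular they share one Hausdorff dimension,
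\[
d=\dim_H\CC_*=0.538\ldots,
\]
for which we refer to~\cite{Po}.

The same cascade occurs in dissipative maps of the plane, and it again ends in a Cantor attractor~\cite{CEK,GST}. De Carvalho, Lyubich and Martens~\cite{CLM} studied the attractors $\CC_F$ of infinitely renormalizable H\'enon-like maps
\[
F(x,y)=(\phi(x,y),x)
\]
with small Jacobian. They found that rigidity is lost. The natural conjugacy between $\CC_*$ and $\CC_F$ is at best $1/2$-H\"older, the set $\CC_F$ lies on no smooth curve, and its fine structure depends on the \emph{average Jacobian}
\[
b=\exp\int\log|\Jac F|\,d\mathbf m ,
\]
where $\mathbf m$ is the unique invariant probability measure on $\CC_F$.

At level $n$ the attractor splits into $2^n$ \emph{pieces}, which are permuted cyclically by $F$. Generically~\cite{CLM}, and for almost every $b$~\cite{HLM}, the geometry is unbounded: the gaps between sibling pieces are not comparable to their diameters. On the other hand, Lyubich and Martens~\cite{LM} proved that the pieces whose shape differs from that of their one-dimensional counterparts make up an exponentially small proportion of level $n$. They deduced that the dimension of the measure $\mathbf m$ is universal.

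These works leave two questions open. The first is due to Avila and appears among the problems that close~\cite{CLM}: is the Hausdorff dimension of $\CC_F$ a function of $b$ alone? It is shown in~\cite{CLM} that this dimension is less than one. A statement that holds $\mathbf m$-almost everywhere gives no upper bound for it, and to our knowledge it has not been determined for any $b\ne0$. The second question is raised at the end of~\cite{LM} and goes back to computer experiments of Feigenbaum: do the exceptional pieces obey a universal law of their own?

A related picture appears at the opposite extreme, that of area-preserving maps, whose period doubling Cantor sets are rigid~\cite{GJM}. Gaidashev and Lilja~\cite{GL} showed that there a positive proportion of the pieces has unbounded geometry. Their idea is to bound the derivative of a stretch of the orbit from above and from below, and to apply it to a piece so deep that these bounds are negligible in comparison with its size. The geometry seen near one point, the \emph{tip}, is then carried along the stretch, and the affected pieces can be counted.

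In this paper we answer both questions, using a similar transport along the orbit for the second.

\bigskip
\noindent{\bf Universality of the Dimension.} {\it The Cantor attractor of every strongly dissipative infinitely renormalizable H\'enon-like diffeomorphism is Ahlfors $d$-regular. Its Hausdorff, packing, box and Assouad dimensions are all equal to $d$, whatever the average Jacobian.}

\bigskip
\noindent{\bf The Law of the Exceptional Pieces.} {\it The number of pieces of level $n$ whose shape differs from the one-dimensional shape by more than $\kappa$ is
\[
N(\kappa)\,\frac{\log\sigma}{\log b}\,n+O(\log n).
\]
Here $\sigma=0.3995\ldots$ is Feigenbaum's scaling factor, $N$ is a universal step function, and $\kappa$ is not one of its jump points.}

\bigskip
Theorems A and B give the precise formulations. Theorem B replaces the exponential upper bound that follows from~\cite{LM} by an asymptotic formula which is linear in $n$, and it says which pieces are exceptional. Theorem A has a consequence that may be unexpected in view of the unbounded geometry: $\CC_F$ is always a quasiconformal image of the middle-third Cantor set (Corollary~\ref{qc}).

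The derivative of a long iterate of a dissipative map has no useful lower bound, so the method of~\cite{GL} cannot be applied as it stands. We show in Proposition~\ref{factor} that all the degeneration sits in one explicit diagonal factor. After this factor is removed, a stretch of length comparable to $n$ has distortion polynomial in $n$, which is negligible on a piece of level $n$. The device of treating the first $\log n$ levels separately from the rest appears in~\cite{LM}. We also replace short analytic arcs by polynomial ones, in the spirit of Yomdin~\cite{Yo}.

\section{Preliminaries}

The constants $C$ and $c$, and those implicit in $O(\cdot)$ and $\asymp$, are positive and may depend on $F$. They never depend on levels, words or points.

A compact set $K\subset\R^2$ is \emph{Ahlfors $d$-regular} if its $d$-dimensional Hausdorff measure satisfies $\HH^d(K\cap B(z,r))\asymp r^d$ for $z\in K$ and $0<r\le1$. To verify this it suffices to find any finite Borel measure on $K$ that satisfies the same bounds for small $r$. The property is preserved by bi-Lipschitz maps, and it implies that the Hausdorff, packing, box and Assouad dimensions of $K$ equal $d$.

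Let $\Omega$ be the set of sequences $\omega=\omega_0\omega_1\ldots$ of zeros and ones. The length of a finite word $w$ is $|w|$, and $j(w)=\sum_k w_k2^k$.

\subsection{The Feigenbaum map}
The fixed point $f$ of period doubling renormalization is even and real analytic on $[-1,1]$. Its only critical point there is $0$, with $f(0)=1$ and $f''(0)<0$. It satisfies
\[
f(f(\lambda x))=\lambda f(x),\qquad \lambda=f(1)=-\sigma .
\]
Moreover $f(\lambda)=0.7589\ldots$, and $2<|f'|<2.6$ on $[f(\lambda),1]$.

\begin{remark}
These facts come from Lanford's computer-assisted construction of $f$~\cite{La}. No further computation is used below.
\end{remark}

Put $I=[\lambda,1]$, and define $g:I\to[f(\lambda),1]$ by $f(g(x))=\lambda x$. Then $0.15<g'<0.2$ and $g(f(y))=f(\lambda y)$. The two contractions
\[
g_0=g,\qquad g_1(x)=\lambda x
\]
map $I$ onto subintervals at distance more than $1/2$ from each other. Their limit set is $\CC_*$. The compositions $g_w=g_{w_0}\circ\dots\circ g_{w_{|w|-1}}$ satisfy $|g_w''/g_w'|\le C$ on $I$, and $\CC_*$ is Ahlfors $d$-regular; see~\cite[Chapters 4, 5 and 8]{Fa}.

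We use two codings $x_*,y_*:\Omega\to\CC_*$, both of them homeomorphisms:
\[
x_*(i\omega)=g_i(x_*(\omega)),\qquad y_*(0\omega)=\lambda y_*(\omega),\qquad y_*(1\omega)=g(x_*(\omega)).
\]
They are related by $x_*=f\circ y_*$.

For a word $v$ let $J_v$ be the convex hull of $y_*(v\Omega)$. Its length is $\asymp\sigma^L$ if $v=0^L$, and $\asymp\sigma^L|g_{v'}'|$ if $v=0^L1v'$. It follows that
\begin{equation}\label{geom}
\begin{gathered}
|y_*(v0\omega)-y_*(v1\omega')|\asymp|J_v|,\\
c\,10^{-|v'|}|J_v|\le|J_{vv'}|\le C\sigma^{|v'|}|J_v|
\end{gathered}
\end{equation}
for all words $v,v'$ and all $\omega,\omega'\in\Omega$.

\subsection{Renormalization for dissipative maps}
Throughout, $F$ is a real analytic infinitely renormalizable H\'enon-like map of the class $\mathcal I_\Omega(\bar\eps)$ of~\cite{CLM}, with $\bar\eps$ small, and $\Jac F$ does not vanish. Its renormalizations are $F_k(x,y)=(\phi_k(x,y),x)$, with $F_0=F$. We put
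\[
\eps_k=\bar\eps^{\,2^k}.
\]
The next theorem collects what we need from \S3, Theorem~4.1 and \S5 of~\cite{CLM}.

\begin{theorem}\label{CLM}
\
\begin{itemize}
\item[1)] For each $k\ge0$ there are a number $\lambda_k$ and analytic maps
\[
\psi^k_0(x,y)=(\gamma_k(x,y),\lambda_ky),\qquad
\psi^k_1(x,y)=(\lambda_kx,\gamma_k(x,y)),
\]
such that $\psi_0^k$ is a diffeomorphism onto its image, $\psi^k_1=F_k\circ\psi^k_0$, and $F_k\circ\psi_1^k=\psi_0^k\circ F_{k+1}$.
\item[2)] There are $\rho<1$ and a complex neighborhood $U$ of $I$ such that, for large $k$, the functions $\phi_k$ and $\gamma_k$ are holomorphic on $U\times U$. On this set
\begin{gather*}
|\phi_k(x,y)-f(x)|+|\gamma_k(x,y)-g(x)|+|\lambda_k-\lambda|=O(\rho^k),\\
|\partial_y\phi_k|+|\partial_y\gamma_k|=O(\eps_k).
\end{gather*}
\item[3)] There are homeomorphisms $z_k:\Omega\to\CC_{F_k}$ which conjugate the dyadic adding machine to $F_k$ and satisfy $z_k(i\omega)=\psi_i^k(z_{k+1}(\omega))$.
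\end{itemize}
\end{theorem}

\begin{remark}
Our normalization differs from that of~\cite{CLM}. We have conjugated each $F_k$ by an affine map, the same in both variables, which puts the tip $z_k(0^\infty)$ at $(1,0)$. The tip is the limit of compositions of the exponentially convergent contractions $\psi_0^k$. So the tips converge exponentially, and 2) is not affected.
\end{remark}

We take for $U$ a $\delta$-neighborhood of $I$, and write $D=(U\times U)\cap\R^2$. If $\delta$ is small and $n_0$ is large, then for $k\ge n_0$:
\begin{itemize}
\item the estimates in 2) also hold for derivatives of order at most two;
\item the maps $\psi_i^k$ send $U\times U$ into itself and contract the maximum norm by a factor $0.45$;
\item $0.1<\partial_x\gamma_k<0.21$ on $D$, and $0.39<|\lambda_k|<0.41$.
\end{itemize}

The following distortion estimate is also from~\cite{CLM}. We include the argument because we use it on all of $D$.

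\begin{lemma}\label{jac}
After increasing $n_0$, we have $|\Jac F_k|\asymp b^{2^k}$ on $D$ for $k\ge n_0$. In particular $b^{2^k}=O(\eps_k)$. Moreover $\partial_y\gamma_k$ has constant sign on $D$, and $|\partial_y\gamma_k|\asymp b^{2^k}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{CLM}(1),
\[
\Jac F_{k+1}=(\Jac F_k\circ\psi_0^k)\,(\Jac F_k\circ\psi_1^k)\,h_k,\qquad
h_k=\frac{\partial_x\phi_k\circ F_k\circ\psi_1^k}{\partial_x\phi_k\circ\psi_0^k}.
\]
Both derivatives in $h_k$ are evaluated at points whose first coordinate is close to $[f(\lambda),1]$. Thus $h_k>0$, and $\log h_k$ is uniformly Lipschitz on $D$.

Iterating the identity, we write $\Jac F_k(z)$ as a product of positive factors and of values of $\Jac F_{n_0}$ at points exponentially close to $\CC_{F_{n_0}}$. Hence $\Jac F_k$ has no zeros in $D$ when $k$ is large. The Lipschitz constants $\ell_k$ of $\log|\Jac F_k|$ then satisfy $\ell_{k+1}\le0.9\,\ell_k+C$, so they are bounded.

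The map $F_k$ is smoothly conjugate to a restriction of $F^{2^k}$. Therefore the average of $\log|\Jac F_k|$ over $\CC_{F_k}$ is $2^k\log b$. This proves the first claim. The last one follows by differentiating $\phi_k(\gamma_k(x,y),\lambda_ky)=\lambda_kx$ in $y$, since $\Jac F_k=-\partial_y\phi_k$.
\end{proof}

\section{The Cantor set}

For a word $w$ of length $m$, the corresponding branch of the \emph{renormalization microscope} is
\[
\Psi_w=\psi^0_{w_0}\circ\dots\circ\psi^{m-1}_{w_{m-1}}.
\]
Write $z=z_0$. The \emph{piece} with label $w$ is $\CC_w=z(w\Omega)=\Psi_w(\CC_{F_m})$. Note that $z(w\omega)=F^{j(w)}(z(0^m\omega))$.

When $m$ is large, the factors of $\Psi_w$ of index at least $n_0$ send $U\times U$ into a tiny ball about a point of $\CC_{F_{n_0}}$. On this ball the composition of the first $n_0$ factors is holomorphic, and its derivative is close to an invertible matrix taken from a fixed compact set. In particular, the maps $\Psi_w$ are holomorphic and uniformly bounded on $U\times U$.

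In this section we approximate $\CC_F$, with an error $O(\eps_m)$, by $2^m$ analytic images of one regular subset of the line. The comparison with $F_m$ has to be made more carefully than by passing to the limit $f$, which would only give an error $O(\rho^m)$.

For $k\ge n_0$ put $f_k(x)=\phi_k(x,0)$ and $G_k(x)=\gamma_k(x,0)$, and define
\[
\bar\psi_0^k(x,y)=(G_k(x),\lambda_ky),\qquad \bar\psi_1^k(x,y)=(\lambda_kx,G_k(x)).
\]
These maps are $O(\eps_k)$-close to $\psi_0^k$ and $\psi_1^k$ in $C^1$. Theorem~\ref{CLM}(1) gives
\begin{equation}\label{rel}
f_k(G_k(x))=\lambda_kx,\qquad G_k(f_{k+1}(y))=f_k(\lambda_ky)+O(\eps_k).
\end{equation}
The second relation holds on a fixed complex neighborhood of $I$, so it may be differentiated.

Let $\bar z_k=(x_k,y_k):\Omega\to D$ be the codings determined by
\[
\bar z_k(i\omega)=\bar\psi^k_i(\bar z_{k+1}(\omega)).
\]
By contraction,
\begin{equation}\label{close}
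z_k=\bar z_k+O(\eps_k),\qquad \bar z_k=(x_*,y_*)+O(\rho^k).
\end{equation}

\begin{lemma}\label{ratio}
For large $k$ and all $\omega\ne\omega'$,
\[
\frac{x_k(\omega)-x_k(\omega')}{x_*(\omega)-x_*(\omega')}=1+O(\rho^k),\qquad
\frac{y_k(\omega)-y_k(\omega')}{y_*(\omega)-y_*(\omega')}=1+O(\rho^k).
\]
Consequently, the sets $Y_k=y_k(\Omega)$ are Ahlfors $d$-regular with uniform constants, and \eqref{geom} holds for $y_k$ and the convex hulls of the sets $y_k(v\Omega)$.
\end{lemma}

\begin{proof}
Suppose that $\omega$ and $\omega'$ first differ at index $n$. Each numerator is a product of $n+1$ factors. For $k\le l<k+n$ there is one factor which is either $\lambda_l$ or a divided difference of $G_l$. The last factor is the difference of one coordinate of $\bar z_{k+n}$ at two sequences with different first letters.

The denominators factor in the same way, and all their factors are bounded away from zero. By \eqref{close}, corresponding factors of index $l$ have ratio $1+O(\rho^l)$. Multiplying these ratios proves the estimates. The rest follows because $y_k\circ y_*^{-1}:\CC_*\to Y_k$ is uniformly bi-Lipschitz.
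\end{proof}

Let $\nu_k$ be the measure on $\Omega$ that corresponds under $y_k$ to the restriction of $\HH^d$ to $Y_k$. It has no atoms, and its mass is $\asymp1$.

On the cylinder $0^L1\Omega$, both $x_k$ and $y_k$ are diffeomorphic functions of the coordinate $x_{k+L+1}$ of the shifted sequence. So they trace a subset of a smooth arc. Let $q_k$ be the slope $dx/dy$ of this arc, and put $q_k(0^\infty)=0$. Then
\[
q_k(1\omega)=\frac{\lambda_k}{G_k'(x_{k+1}(\omega))},\qquad
q_k(0\omega)=\frac{G_k'(x_{k+1}(\omega))}{\lambda_k}\,q_{k+1}(\omega).
\]
Since $|G_k'/\lambda_k|<0.6$, the functions $q_k$ are uniformly bounded. Define
\[
t_k=(q_k,1),\qquad c_{k,0}(\omega)=\lambda_k,\qquad c_{k,1}(\omega)=G_k'(x_{k+1}(\omega))\,q_{k+1}(\omega).
\]
On each cylinder $0^L1\Omega$, the number $y_k(i\omega)$ is a diffeomorphic function of $y_{k+1}(\omega)$, with derivative $c_{k,i}(\omega)$. The chain rule and the change of variables formula for $\HH^d$ on the line give
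\begin{equation}\label{conformal}
\begin{gathered}
D\bar\psi_i^k(\bar z_{k+1}(\omega))\,t_{k+1}(\omega)=c_{k,i}(\omega)\,t_k(i\omega),\\
d\nu_k(i\omega)=|c_{k,i}(\omega)|^d\,d\nu_{k+1}(\omega).
\end{gathered}
\end{equation}

\begin{lemma}\label{defect}
Uniformly on $\Omega$, $x_k=f_k(y_k)+O(\eps_k)$ and $q_k=f_k'(y_k)+O(\eps_k)$.
\end{lemma}

\begin{proof}
Let $E_k=\sup|x_k-f_k(y_k)|$ and $E_k'=\sup|q_k-f_k'(y_k)|$. Both sequences are bounded. On $1\Omega$ the two differences vanish, by the first relation in \eqref{rel}. On $0\Omega$ we use the second relation and its derivative, and obtain
\[
E_k\le0.21\,E_{k+1}+C\eps_k,\qquad E_k'\le0.6\,E'_{k+1}+CE_{k+1}+C\eps_k .
\]
Iterating these inequalities proves the lemma.
\end{proof}

For a word $w$ of large length $m$, consider the curve
\[
\Gamma_w(y)=\Psi_w(f_m(y),y).
\]
It is holomorphic and uniformly bounded on a fixed complex neighborhood of $I$. Hence its derivatives of any fixed order are uniformly bounded near $I$.

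\begin{lemma}\label{curves}
For $|w|=m$, $i\in\{0,1\}$ and $\omega\in\Omega$,
\begin{align}
z(w\omega)&=\Gamma_w(y_m(\omega))+O(\eps_m),\label{position}\\
\Gamma_{wi}'(y_{m+1}(\omega))&=c_{m,i}(\omega)\,\Gamma_w'(y_m(i\omega))+O(\eps_m).\label{tangent}
\end{align}
\end{lemma}

\begin{proof}
The maps $\Psi_w$ are uniformly $C^2$ near $I\times I$. So \eqref{position} follows from \eqref{close} and Lemma~\ref{defect}. The same lemma gives
\[
\Gamma_w'(y_m(\omega))=D\Psi_w(\bar z_m(\omega))\,t_m(\omega)+O(\eps_m).
\]
Apply this formula to the word $wi$. In $\Psi_{wi}=\Psi_w\circ\psi_i^m$ replace $\psi_i^m$ by $\bar\psi_i^m$, at a cost $O(\eps_m)$. Then \eqref{conformal} and the formula for the word $w$ give \eqref{tangent}.
\end{proof}

\section{Expansion and contraction in the pieces}

The branch $\Psi_w$ follows an orbit of length $j(w)$, so it contracts area by roughly $b^{j(w)}$. We now show that this contraction is applied entirely to the vertical direction.

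\begin{proposition}\label{factor}
Let $w$ be a word of large length $m$, and let $p,p'\in D$. There is a matrix $B$, with $\|B\|\le C^m$ and $\|B^{-1}\|\le C^m$, such that
\[
\Psi_w(p')-\Psi_w(p)=B\begin{pmatrix}1&0\\0&b^{j(w)}\end{pmatrix}(p'-p).
\]
The derivative $D\Psi_w(p)$ has a factorization of the same form.
\end{proposition}

\begin{proof}
Follow $p$ and $p'$ through the factors of $\Psi_w$. For $n_0\le k<m$, let $M_k$ be the average of $D\psi^k_{w_k}$ over the segment joining the two points at level $k+1$. Let $M$ be the corresponding average for the composition of the first $n_0$ factors. The matrices $M$ and $M^{-1}$ are uniformly bounded.

The product $P=MM_{n_0}\cdots M_{m-1}$ sends $p'-p$ to $\Psi_w(p')-\Psi_w(p)$. If $p=p'$, it equals $D\Psi_w(p)$.

Put $j_k=\sum_{l<k}w_l2^l$ and $S_k=\diag(1,b^{j_k})$. Then $P=BS_m$, where
\[
B=MS_{n_0}^{-1}\prod_{k=n_0}^{m-1}S_kM_kS_{k+1}^{-1}.
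\]
Let $\alpha_k$ and $\beta_k$ be the averages of $\partial_x\gamma_k$ and $\partial_y\gamma_k$ that enter $M_k$. We have $\alpha_k\asymp1$, and $|\beta_k|\asymp b^{2^k}$ by Lemma~\ref{jac}. According as $w_k=0$ or $w_k=1$, the matrix $S_kM_kS_{k+1}^{-1}$ is
\[
\begin{pmatrix}\alpha_k&b^{-j_k}\beta_k\\0&\lambda_k\end{pmatrix}
\qquad\text{or}\qquad
\begin{pmatrix}\lambda_k&0\\b^{j_k}\alpha_k&b^{-2^k}\beta_k\end{pmatrix}.
\]
Since $0\le j_k<2^k$ and $b<1$, both matrices have bounded entries, and their determinants are bounded away from zero. This gives the bounds on $B$.
\end{proof}

For the rest of the paper, let
\[
m(n)=\min\{m:\ \eps_m\le100^{-n}\}.
\]
Then $m(n)\to\infty$ and $2^{m(n)}\le Cn$. So there is a constant $A$ such that, for large $n$ and $m=m(n)$, the matrices of Proposition~\ref{factor} satisfy
\begin{equation}\label{poly}
\|B\|\le n^A,\qquad\|B^{-1}\|\le n^A.
\end{equation}

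\begin{remark}
The integer $n$ measures the depth of a piece, and $m=m(n)$ splits its label in two. On the levels from $m$ on, the dynamics is one-dimensional up to an error much smaller than the piece. The first $m$ levels describe an orbit of length $O(n)$, along which the piece is then transported.
\end{remark}

\begin{lemma}\label{separation}
There is $c_0>0$ such that $|z(\omega)-z(\omega')|\ge c_0\,11^{-n}$ whenever $\omega$ and $\omega'$ first differ at index $n$.
\end{lemma}

\begin{proof}
For bounded $n$ this holds because $z$ is a homeomorphism. Let $n$ be large and $m=m(n)$, and remove the first $m$ letters from $\omega$ and $\omega'$. By Lemma~\ref{ratio}, the values of $x_m$ at the resulting sequences differ by at least $c\,10^{-n}$. By \eqref{close}, so do the first coordinates of $z_m$. Proposition~\ref{factor} and \eqref{poly} now give $|z(\omega)-z(\omega')|\ge c\,n^{-A}10^{-n}$.
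\end{proof}

\section{Ahlfors regularity}

The curves $\Gamma_w$ can be folded very sharply, and this is the source of the unbounded geometry. The next lemma shows that a bounded number of folds does no harm to the measure.

\begin{lemma}\label{polynomial}
Let $Y\subset\R$ be Ahlfors $d$-regular, and let $Q:\R\to\R^2$ be a polynomial map of degree at most $4$.
\begin{itemize}
\item[1)] For every closed disk $E$ of radius $r$,
\[
\int_{Y\cap Q^{-1}(E)}|Q'|^d\,d\HH^d\le Cr^d .
\]
\item[2)] If $T$ is an interval of length at most $1$ centered at a point of $Y$, then
\[
\int_{Y\cap T}|Q'|^d\,d\HH^d\ge c\,\bigl(|T|\max_T|Q'|\bigr)^d .
\]
\end{itemize}
The constants depend only on the regularity constants of $Y$ and on its total measure.
\end{lemma}

\begin{proof}
We may assume that $Q$ is not constant.

1) The set $Q^{-1}(E)$ is defined by a polynomial inequality of degree at most $8$, so it consists of at most four intervals. On each such interval $T$, Markov's inequality for polynomials gives $|T|\max_T|Q'|\le Cr$. Also $\HH^d(Y\cap T)\le C|T|^d$.

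2) Choose a component $p$ of $Q'$ with $\max_T|p|\ge\frac12\max_T|Q'|$. Let $0<\theta<1$. If $a$ is a complex root of $p$, and $y\in T$ satisfies $|y-a|\ge\theta|T|$, then $|y-a|\ge\frac\theta2\max_{y'\in T}|y'-a|$. Hence
\[
|p|\ge(\theta/2)^3\max_T|p|
\]
on $T$, outside at most three intervals of length $2\theta|T|$. These intervals meet $Y$ in a set of measure at most $C\theta^d|T|^d$. For a small fixed $\theta$ this is less than half of $\HH^d(Y\cap T)\ge c|T|^d$.
\end{proof}

\begin{thmA}
Let $F$ be a strongly dissipative infinitely renormalizable H\'enon-like map with nonvanishing Jacobian, and let $d=\dim_H\CC_*$. There is a constant $C>1$ such that
\[
C^{-1}r^d\le\HH^d(\CC_F\cap B(p,r))\le Cr^d
\]
for all $p\in\CC_F$ and $0<r\le1$. In particular $\dim_H\CC_F=d$ and $0<\HH^d(\CC_F)<\infty$.
\end{thmA}

\begin{proof}
We construct a measure on $\CC_F$ and then estimate its value on small disks.

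\proofpart{Part 1) Construction of the measure.}

For large $m$ define a measure $\mu_m$ on $\Omega$ by
\[
d\mu_m(w\omega)=|\Gamma_w'(y_m(\omega))|^d\,d\nu_m(\omega),\qquad|w|=m.
\]
By \eqref{conformal}, on the cylinder $wi\Omega$ the measures $\mu_{m+1}$ and $\mu_m$ have densities
\[
|\Gamma'_{wi}(y_{m+1}(\omega))|^d\qquad\text{and}\qquad|c_{m,i}(\omega)\,\Gamma_w'(y_m(i\omega))|^d
\]
with respect to $\nu_{m+1}$. Since $d<1$, we have $\bigl||s|^d-|s'|^d\bigr|\le|s-s'|^d$ for any vectors $s$ and $s'$. So by \eqref{tangent} the two densities differ by $O(\eps_m^d)$.

There are $2^{m+1}$ cylinders. Thus $\|\mu_{m+1}-\mu_m\|\le C2^m\eps_m^d$ in total variation. The measures $\mu_m$ therefore converge to a finite measure $\mu$, and
\begin{equation}\label{tv}
\|\mu-\mu_m\|\le C2^m\eps_m^d .
\end{equation}

\proofpart{Part 2) Reduction to a polynomial curve.}

Fix $p=z(\omega^0)$ and a small $r>0$, and let
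\[
E=\{\omega\in\Omega:\ |z(\omega)-p|\le r\}.
\]
We have to show that $\mu(E)\asymp r^d$. All the terms $o(\cdot)$ below are uniform in $p$ as $r\to0$.

Let $n$ be the largest integer with $c_0\,11^{-n}>2r$, so that $r\asymp11^{-n}$. Put $m=m(n)$ and write $\omega^0=w\omega^1$ with $|w|=m$. Then $\eps_m=o(r)$, and the right side of \eqref{tv} is $O(n\,100^{-dn})=o(r^d)$.

Let $a=y_m(\omega^1)$ and $T=[a-2^{-n},a+2^{-n}]$. Suppose that a sequence $w\omega$ has the same first $n$ letters as $\omega^0$. Then $|y_m(\omega)-a|\le C\sigma^{n-m}$, by \eqref{geom} and Lemma~\ref{ratio}. As $\sigma<1/2$ and $m=O(\log n)$, this gives $y_m(\omega)\in T$. By Lemma~\ref{separation}, this applies to every element of $E$. Hence $E$ can be identified with a subset $E'$ of $Y_m\cap T$.

Let $Q$ be the Taylor polynomial of $\Gamma_w$ of degree $4$ at $a$. On $T$,
\[
|\Gamma_w-Q|+|\Gamma_w'-Q'|\le C\,16^{-n}=o(r).
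\]
Together with \eqref{position} this gives
\begin{equation}\label{zQ}
z(w\omega)-p=Q(y_m(\omega))-Q(a)+o(r)\qquad\text{if }y_m(\omega)\in T.
\end{equation}
Together with \eqref{tv} it gives
\begin{equation}\label{muQ}
\mu(E)=\int_{E'}|Q'|^d\,d\HH^d+o(r^d).
\end{equation}

\proofpart{Part 3) The upper and the lower bound.}

By \eqref{zQ}, the set $Q(E')$ lies in the disk of radius $2r$ about $Q(a)$. Lemma~\ref{polynomial}(1) and \eqref{muQ} give $\mu(E)\le Cr^d$.

For the lower bound, take a sequence $w\omega$ that first differs from $\omega^0$ at index $n$. Then $y_m(\omega)\in T$, and $|z(w\omega)-p|>2r$ by Lemma~\ref{separation}. By \eqref{zQ}, $|Q(y_m(\omega))-Q(a)|>r$. So there is an interval $T'\subset T$, centered at $a$, with
\[
\max_{T'}|Q-Q(a)|=r/2 .
\]
It satisfies $|T'|\max_{T'}|Q'|\ge r$. Moreover $Y_m\cap T'\subset E'$, again by \eqref{zQ}. Lemma~\ref{polynomial}(2) and \eqref{muQ} give $\mu(E)\ge cr^d$.

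The image of $\mu$ under $z$ thus has the required bounds, and the theorem follows.
\end{proof}

A compact set $K$ is \emph{uniformly perfect} if for some $\theta>0$ it meets every annulus $\{\theta r\le|p'-p|\le r\}$ with $p\in K$ and $0<r<\diam K$. It is \emph{uniformly disconnected} if for some $\theta>0$ no two distinct points $p,p'\in K$ are joined by a finite chain in $K$ with steps at most $\theta|p-p'|$. MacManus~\cite{Ma} proved that a compact planar set with both properties is the image of the middle-third Cantor set under a quasiconformal homeomorphism of the sphere.

\begin{corollary}\label{qc}
The attractor $\CC_F$ is the image of the middle-third Cantor set under a quasiconformal homeomorphism of the sphere. In particular, it lies on a quasicircle.
\end{corollary}

\begin{proof}
For small fixed $\theta$, Theorem A shows that $\CC_F$ has less measure in $B(p,\theta r)$ than in $B(p,r)$. So $\CC_F$ is uniformly perfect.

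Next, let $r=|p-p'|$, and consider a chain from $p$ to $p'$ with steps at most $\theta r$. It contains at least $c/\theta$ points of $B(p,r)$ whose mutual distances exceed $\theta r$. Theorem A then gives $\theta^{-1}(\theta r)^d\le Cr^d$. Since $d<1$, this is impossible for small $\theta$.
\end{proof}

\begin{remark}
The introduction of~\cite{CLM} infers from unbounded geometry that $\CC_F$ is generically not quasiconformally equivalent to the standard Cantor set. By Corollary~\ref{qc}, that statement has to be restricted to homeomorphisms which respect the dynamical labels of the pieces. Two sibling pieces may run alongside each other, but the set can always be cut into well separated parts in another way.
\end{remark}

\section{Exceptional pieces}

\subsection{Exceptional geometry near the tip}

We identify $\R$ with the horizontal axis in $\R^2$. For nonconstant continuous maps $Z,X:\Omega\to\R^2$, put
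\[
\Delta(Z,X)=\inf_S\ \frac{\sup_\Omega|S\circ Z-X|}{\diam X(\Omega)},
\]
where $S$ runs over the similarities of the plane.

\begin{definition}
For a word $W$ let $Z_W(\omega)=z(W\omega)$ and $X_W(\omega)=x_*(W\omega)$. The \emph{precision} of the piece $\CC_W$ is $\Delta_W=\Delta(Z_W,X_W)$. The piece is \emph{$\kappa$-exceptional} if $\Delta_W>\kappa$.
\end{definition}

This is a pointwise version of the precision used in~\cite{LM}. There a box and its two sub-boxes are compared with three intervals. Here every point of the attractor in the piece is compared with its one-dimensional counterpart, and the surrounding boxes play no role.

\begin{lemma}\label{Delta}
\
\begin{itemize}
\item[1)] $|\Delta(Z,X)-\Delta(Z',X')|\le C\bigl(\Delta(Z,Z')+\Delta(X,X')\bigr)$, with an absolute constant $C$.
\item[2)] Let $Y$ be real valued, and let $\Gamma$ be a $C^1$ curve defined on the convex hull $J$ of $Y(\Omega)$. If $|\Gamma'(y)-\Gamma'(a)|\le\theta|\Gamma'(a)|$ on $J$, for some $a\in J$ with $\Gamma'(a)\ne0$, then $\Delta(\Gamma\circ Y,Y)\le\theta$.
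\end{itemize}
\end{lemma}

\begin{proof}
1) The quantity $\Delta$ is at most $1$, and it does not change when a similarity is applied to either argument. So we may assume that $Z'$ and $X'$ have images of diameter $1$, and that $\sup|Z-Z'|$ and $\sup|X-X'|$ are small and as close as we like to $\Delta(Z,Z')$ and $\Delta(X,X')$. In both infima on the left only similarities of ratio at most $5$ need to be considered. The claim follows.

2) Compare $\Gamma$ with its affine approximation at $a$, which is the restriction of a similarity to the real axis.
\end{proof}

In particular, $\Delta$ is symmetric and satisfies the triangle inequality, both up to an absolute factor.

Near the tip, the attractor lies along a parabola with a vertical tangent. Its pieces are therefore shaped by the coordinate $y$, whereas the one-dimensional pieces are shaped by $x=f(y)$, which behaves like $y^2$. This discrepancy defines a universal family of numbers. Let $\UU$ consist of the empty word and of all the words that begin with $1$. Put
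\[
\delta_u=\Delta\bigl(y_*(u\,\cdot),\ y_*(u\,\cdot)^2\bigr),\qquad
N(\kappa)=\#\{u\in\UU:\ \delta_u>\kappa\}.
\]

\begin{lemma}\label{N}
We have $\delta_u\asymp|J_u|$ for $u\in\UU$. Hence $N(\kappa)$ is finite, and $N(\kappa)\asymp\kappa^{-d}$ as $\kappa\to0$.
\end{lemma}

\begin{proof}
If $u$ is not empty, then $J_u\subset[f(\lambda),1]$. So the image of $y_*(u\,\cdot)^2$ has diameter $\asymp|J_u|$ for every $u\in\UU$. Approximating $y^2$ by an affine function gives $\delta_u\le C|J_u|$.

By \eqref{geom}, the set $y_*(u\Omega)$ contains three points at mutual distances $\asymp|J_u|$. The second divided difference of $y^2$ is $1$. So any affine function differs from $y^2$ by at least $c|J_u|^2$ at one of these points. This gives $\delta_u\ge c|J_u|$.

By \eqref{geom} and the regularity of $\CC_*$, the set $y_*(u\Omega)$ has measure $\asymp|J_u|^d$. Each sequence has a bounded number of prefixes $u$ with $s<|J_u|\le2s$. So there are $O(s^{-d})$ such words, and summing over dyadic values of $s$ gives $N(\kappa)=O(\kappa^{-d})$. Conversely, for small $s$ the sets $y_*(u\Omega)$ with $u\in\UU$ and $s<|J_u|\le Cs$ cover $y_*(1\Omega)$. So there are at least $cs^{-d}$ of them.
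\end{proof}

Let now $n$ be large and $m=m(n)$. Every word $W$ of length $n$ can be written uniquely as
\[
W=wv,\qquad |w|=m,\qquad v=0^Lu,\qquad u\in\UU .
\]
We attach to it the number $j=j(w)$, the maps
\[
X(\omega)=x_m(v\omega),\qquad Y(\omega)=y_m(v\omega),
\]
the convex hull $J$ of $Y(\Omega)$, and $R=\max_{y\in J}|y|$. By Lemma~\ref{ratio} and \eqref{geom},
\begin{equation}\label{sizes}
R\asymp\sigma^L,\qquad |J|\asymp R\,|J_u|\le C\sigma^{n-m},\qquad \diam X(\Omega)\asymp R\,|J| .
\end{equation}
For the last relation use $x_*=f\circ y_*$. If $u$ is not empty, then $|f'|\asymp\sigma^L$ on $J_v$. If $u$ is empty, both sides are $\asymp\sigma^{2L}$.

From now on, $o(1)$ denotes a quantity that tends to zero as $n\to\infty$, uniformly in the words under consideration.

\begin{proposition}\label{tip}
With this notation:
\begin{itemize}
\item[1)] $\Delta(X,X_W)=o(1)$;
\item[2)] $\Delta(Y,X_W)\le C|J_u|+o(1)$;
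\item[3)] for each fixed $u\in\UU$, $\Delta(Y,X_W)=\delta_u+o(1)$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma~\ref{ratio},
\[
\Delta(X,x_*(v\,\cdot))=O(\rho^m),\qquad\Delta(Y,y_*(v\,\cdot))=O(\rho^m).
\]
Next, $X_W=g_w\circ x_*(v\,\cdot)$. Here $|g_w''/g_w'|\le C$, and $x_*(v\Omega)$ has diameter $O(\sigma^{n-m})$. So $\Delta(X_W,x_*(v\,\cdot))=o(1)$ by Lemma~\ref{Delta}(2). This proves 1).

It also shows that
\[
\Delta(Y,X_W)=\Delta\bigl(y_*(u\,\cdot),\ f(\lambda^Ly_*(u\,\cdot))\bigr)+o(1).
\]
If $u$ is not empty, the derivative of $y\mapsto f(\lambda^Ly)$ has relative variation $O(|J_u|)$ on $J_u$. This gives 2), which is trivial for the empty word. If $u$ is fixed, then $L\to\infty$, and
\[
f(\lambda^Ly)=1+\tfrac12f''(0)\lambda^{2L}y^2+O(\sigma^{4L}).
\]
This gives 3).
\end{proof}

\subsection{The number of exceptional pieces}

We now transport the pieces near the tip along the orbit. Their vertical size is about $\sigma^n$, and their horizontal size is about $\sigma^{2n}$. By Proposition~\ref{factor}, $j$ iterates shrink the vertical size by the factor $b^j$. The exceptional shape should therefore persist until $b^j$ reaches $\sigma^n$, that is, up to the time
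\[
j_n=n\,\frac{\log\sigma}{\log b}.
\]

\begin{thmB}
Let $F$ be as in Theorem A, with average Jacobian $b$. Let $\kappa>0$ be different from all the numbers $\delta_u$. Then, as $n\to\infty$,
\[
\#\{W\in\{0,1\}^n:\ \Delta_W>\kappa\}=N(\kappa)\,\frac{\log\sigma}{\log b}\,n+O(\log n).
\]
More precisely, the collection of $\kappa$-exceptional pieces of level $n$ differs by $O(\log n)$ elements from the collection
\[
\bigl\{F^j(\CC_{0^{n-|u|}u}):\ 0\le j\le j_n,\ u\in\UU,\ \delta_u>\kappa\bigr\}.
\]
The implied constants depend on $F$ and $\kappa$.
\end{thmB}

\begin{proof}
We keep the notation of the previous subsection. By \eqref{close} and \eqref{position}, the map $Z_W$ differs by $O(\eps_m)$ from both $\Gamma_w\circ Y$ and $\Psi_w(X,Y)$. By Lemma~\ref{separation} its image has diameter at least $c_0\,11^{-n}$. So replacing $Z_W$ by either of these maps changes $\Delta$ by $o(1)$.

We have $\Gamma_w'(y)=D\Psi_w(f_m(y),y)\,(f_m'(y),1)$. Proposition~\ref{factor} and \eqref{poly} give, on $J$ and on $D$ respectively,
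\begin{equation}\label{bounds}
|\Gamma_w'|\ge n^{-A}b^j,\qquad|\partial_x\Psi_w|\ge n^{-A},\qquad|\partial_y\Psi_w|\le n^Ab^j .
\end{equation}
We divide the words $W$ into three classes, according to the size of $b^j/R$.

\proofpart{Part 1) Early pieces: $b^j\ge n^{A+1}R$.}

On $J$ the derivative $\Gamma_w'$ varies by at most $C|J|\le CR$. By \eqref{bounds} this is $O(|\Gamma_w'|/n)$. So $\Delta(Z_W,Y)=o(1)$, and
\[
\Delta_W=\Delta(Y,X_W)+o(1).
\]

Choose $k=k(\kappa)$ so large that, for $|u|\ge k$, both $\delta_u$ and the term $C|J_u|$ in Proposition~\ref{tip}(2) are less than $\kappa/2$. For large $n$, no early piece with $|u|\ge k$ is exceptional. For the finitely many remaining words $u$, Proposition~\ref{tip}(3) shows that an early piece is exceptional exactly when $\delta_u>\kappa$.

For each of these words $R\asymp\sigma^{n-m}$, and $R$ does not depend on $w$. So the piece is early exactly when $j$ is at most a threshold of the form $j_n+O(\log n)$. All such values of $j$ are attained by words $w$ of length $m$. Indeed, $b^{2^m}=O(100^{-n})$ by Lemma~\ref{jac}, so that $2^m>2j_n$ for large $n$.

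Finally, $\CC_W=F^j(\CC_{0^{n-|u|}u})$. The early exceptional pieces thus agree with the collection in the theorem up to $O(\log n)$ elements.

\proofpart{Part 2) Late pieces: $b^j\le n^{-2A-1}R$.}

Fix a point $(X^0,Y^0)$ in the image of $(X,Y)$, and let $e=\partial_x\Psi_w(X^0,Y^0)$. Moving first horizontally and then vertically, we obtain from \eqref{sizes} and \eqref{bounds}
\[
\Psi_w(X,Y)-\Psi_w(X^0,Y^0)=(X-X^0)\bigl(e+O(\sigma^{n-m})\bigr)+O(n^Ab^j|J|).
\]
Here $|e|\ge n^{-A}$, so $\sigma^{n-m}=o(|e|)$. Also
\[
n^Ab^j|J|\le n^{-A-1}R|J|=o\bigl(|e|\diam X(\Omega)\bigr).
\]
Thus $\Delta(Z_W,X)=o(1)$. By Proposition~\ref{tip}(1), $\Delta_W=o(1)$. No late piece is exceptional when $n$ is large.

\proofpart{Part 3) Intermediate pieces: $n^{-2A-1}R<b^j<n^{A+1}R$.}

Suppose first that $|J|\le n^{-3A-2}R$. Then $\Gamma_w'$ varies on $J$ by at most $C|J|\le Cn^{-A-1}b^j$, so $\Delta(Z_W,Y)=o(1)$ as in Part 1. Also $|J_u|\asymp|J|/R=o(1)$. By Proposition~\ref{tip}(2), $\Delta_W=o(1)$.

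Suppose now that $|J|>n^{-3A-2}R$. Since $|J|/R\le C\sigma^{|u|}$, we get $|u|=O(\log n)$. Hence $L=n-O(\log n)$, and $j=j_n+O(\log n)$. This leaves $O(\log n)$ possibilities for $w$. It remains to show that each of them occurs in a bounded number of these exceptional pieces.

Fix $w$, and put $p=\Gamma_w'(0)$ and $q=\Gamma_w''(0)$. On $J$,
\[
\Gamma_w'(y)=p+qy+O(R^2).
\]
The number $R$ is exponentially small in $n$, and $R<n^{2A+1}b^j$. By \eqref{bounds}, the error term is therefore $o(|\Gamma_w'(y)|)$.

Let $a_w\in\R$ minimize $|p+qy|$, so that $|p+qy|\ge|q|\,|y-a_w|$ for all real $y$. The relative variation of $\Gamma_w'$ on $J$ is then at most $C|J|/\dist(J,a_w)+o(1)$. Lemma~\ref{Delta} and Proposition~\ref{tip}(2) give
\[
\Delta_W\le C\,\frac{|J|}{\dist(J,a_w)}+C\,\frac{|J|}{R}+o(1).
\]
Since $\dist(J,0)\le R$, an exceptional piece must satisfy
\begin{equation}\label{near}
\dist(J,a)\le K|J|
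\end{equation}
for $a=a_w$ or $a=0$, with a constant $K=K(\kappa)$.

For a given $a$, only boundedly many words $v$ of length $n-m$ satisfy \eqref{near}. To see this, let $v$ be the one with the longest interval $J$, and let $v'$ be any other. All points of the two intervals are within $(2K+2)|J|$ of each other. Suppose that the longest common prefix of $v$ and $v'$ has length $n-m-l$. By \eqref{geom} and Lemma~\ref{ratio}, the sets $y_m(v\Omega)$ and $y_m(v'\Omega)$ are at distance at least $c\sigma^{-l}|J|$. So $l$ is bounded in terms of $K$, and hence so is the number of words $v'$.

There are thus $O(\log n)$ exceptional intermediate pieces. Together with Parts 1 and 2, this proves the theorem.
\end{proof}

\begin{corollary}
For every $\kappa>0$, the $\kappa$-exceptional pieces of level $n$ have total $\mathbf m$-measure $O(n2^{-n})$. For small $\kappa$ this order is exact, and the average Jacobian can be read off from the growth rate of their number.
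\end{corollary}

\begin{proof}
Each piece of level $n$ has measure $2^{-n}$. The number of exceptional pieces is monotone in $\kappa$, and $N(\kappa)>0$ for small $\kappa$ by Lemma~\ref{N}. Apply Theorem B to values of $\kappa$ outside the countable set $\{\delta_u\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CLM} A. de Carvalho, M. Lyubich and M. Martens, Renormalization in the H\'enon family, I: universality but non-rigidity, \emph{J. Stat. Phys.} \textbf{121} (2005), 611--669; arXiv:math/0508477.

\bibitem{CEK} P. Collet, J.-P. Eckmann and H. Koch, Period doubling bifurcations for families of maps on $\R^n$, \emph{J. Stat. Phys.} \textbf{25} (1981), 1--14.

\bibitem{CT} P. Coullet and C. Tresser, It\'erations d'endomorphismes et groupe de renormalisation, \emph{J. Phys. Colloques} \textbf{39} (1978), C5, 25--28.

\bibitem{Fa} K. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, Chichester, 1997.

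\bibitem{Fe} M. J. Feigenbaum, Quantitative universality for a class of nonlinear transformations, \emph{J. Stat. Phys.} \textbf{19} (1978), 25--52.

\bibitem{GJM} D. Gaidashev, T. Johnson and M. Martens, Rigidity for infinitely renormalizable area-preserving maps, \emph{Duke Math. J.} \textbf{165} (2016), 129--159.

\bibitem{GL} D. Gaidashev and D. Lilja, On the geometry of period doubling invariant sets for area-preserving maps, arXiv:1803.00917.

\bibitem{GST} J.-M. Gambaudo, S. van Strien and C. Tresser, H\'enon-like maps with strange attractors: there exist $C^\infty$ Kupka--Smale diffeomorphisms on $S^2$ with neither sinks nor sources, \emph{Nonlinearity} \textbf{2} (1989), 287--304.

\bibitem{HLM} P. Hazard, M. Lyubich and M. Martens, Renormalizable H\'enon-like maps and unbounded geometry, \emph{Nonlinearity} \textbf{25} (2012), 397--420.

\bibitem{La} O. E. Lanford III, A computer-assisted proof of the Feigenbaum conjectures, \emph{Bull. Amer. Math. Soc.} \textbf{6} (1982), 427--434.

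\bibitem{LM} M. Lyubich and M. Martens, Probabilistic universality in two-dimensional dynamics, arXiv:1106.5067.

\bibitem{Ma} P. MacManus, Catching sets with quasicircles, \emph{Rev. Mat. Iberoamericana} \textbf{15} (1999), 267--277.

\bibitem{Po} M. Pollicott, Dimension of the Feigenbaum attractor, arXiv:2606.12052.

\bibitem{Su} D. Sullivan, Bounds, quadratic differentials, and renormalization conjectures, in \emph{AMS Centennial Publications}, Vol. II, Amer. Math. Soc., 1992, 417--466.

\bibitem{Yo} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} \textbf{57} (1987), 285--300.

\end{thebibliography}

\end{document}
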